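\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\Sc}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\begin{document}
\title{\large\bf DETERMINING A MEAN CONVEX THREE-MANIFOLD UP TO ITS HORIZON FROM THE AREAS OF ALL MINIMAL DISCS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf ABSTRACT}\end{center}
We prove that every compact Riemannian three-manifold with strictly mean convex boundary is determined, outside its outermost closed minimal surfaces, by the areas of the immersed minimal discs spanning its boundary curves. In particular, generalized boundary rigidity holds for all such manifolds that contain no closed minimal surface. If such a manifold is a ball, embedded discs suffice. We assume no minimal foliation, analyticity or curvature condition, and we recover regions that no least-area surface enters. This requires unstable and degenerate discs. We construct a disc through any prescribed point by adding rapidly oscillating boundary layers, which are corrected to exact solutions by a Carleman estimate. We also show that nondegenerate discs are dense for every such metric. Higher-order linearization then gives a local isometry along every disc, and these isometries are glued together.

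\smallskip
{\bf keywords}: generalized boundary rigidity; unstable minimal discs; unique identifiability; higher-order linearization; Runge approximation; Carleman estimates.

{\small\tableofcontents}

\section{Introduction}
\subsection{Mathematical setup and statement of main results}

Throughout, $(M,g)$ is a smooth, compact, connected Riemannian three-manifold whose boundary is nonempty and strictly mean convex. Let $\D\subset\C$ be the closed unit disc and $\Sc=\partial\D$. For an immersed curve $\gamma:\Sc\to\partial M$ we consider the Plateau problem
\begin{equation}\label{plateau}
\begin{cases}
H_g(\iota)=0 & \text{in }\D,\\
\iota=\gamma & \text{on }\Sc,
\end{cases}
\end{equation}
where $\iota:\D\to M$ is a smooth immersion and $H_g$ is its mean curvature. We call a solution an \emph{anchored disc}. By the maximum principle and Hopf's lemma, it meets $\partial M$ only along $\Sc$, and it does so transversally.

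Problem \eqref{plateau} may have no solution or many, so the measurements are sets:
\begin{align*}
\mathcal A_g(\gamma)&=\{\operatorname{Area}_g(\iota):\ \iota\text{ solves \eqref{plateau}}\},\\
\mathcal A^{\mathbf e}_g(\gamma)&=\{\operatorname{Area}_g(\iota):\ \iota\text{ solves \eqref{plateau} and is an embedding}\}.
\end{align*}
They carry no labels or multiplicities, and the metric of $\partial M$ is not given. The inverse problems are
\[
\mathcal A_g\longrightarrow (M,g)\qquad\text{and}\qquad \mathcal A^{\mathbf e}_g\longrightarrow (M,g).
\]

\begin{defn}(\textbf{Exterior region}).
A closed minimal surface is a compact embedded minimal surface without boundary, possibly one-sided. The \emph{exterior region} $E\subset M$ consists of the points that can be joined to $\partial M$ by a path meeting no closed minimal surface.
\end{defn}

Thus $E$ is the part of $M$ outside the horizon, that is, outside the outermost closed minimal surfaces. If there are none, then $E=M$. Let $(M_1,g_1)$ and $(M_2,g_2)$ be two manifolds as above, whose boundaries are identified with one smooth surface $\partial M$. They need not be diffeomorphic a priori.

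\begin{thm}\label{main}
If $\mathcal A_{g_1}(\gamma)=\mathcal A_{g_2}(\gamma)$ for every immersed $\gamma$, then there is an isometry
\[
\Phi:(E_1,g_1)\to(E_2,g_2),\qquad \Phi|_{\partial M}=\mathrm{Id}.
\]
In particular, if $M_1$ contains no closed minimal surface, then $\Phi$ is an isometry of $M_1$ onto $M_2$.
\end{thm}

\begin{thm}\label{emb}
Let $M_1$ be diffeomorphic to a ball and contain no closed minimal surface. If $\mathcal A^{\mathbf e}_{g_1}(\gamma)=\mathcal A^{\mathbf e}_{g_2}(\gamma)$ for every embedded $\gamma$, then there is an isometry of $M_1$ onto $M_2$ that is the identity on $\partial M$.
\end{thm}

The first theorem rests on the following existence result.

\begin{thm}\label{exist}
Every point of $E$ lies on an anchored disc.
\end{thm}

\subsection{Background and motivation}

The generalized boundary rigidity problem asks whether the areas of minimal surfaces with boundary on $\partial M$ determine $(M,g)$. It was posed, for least areas, by Alexakis, Balehowsky and Nachman \cite{ABN}; see \cite{CLT,BLST,ALLS} for the general formulation. It is the two-dimensional counterpart of boundary and lens rigidity for geodesics \cite{SUV}. In holography it appears as the reconstruction of a bulk metric from areas \cite{RT,BCFK}.

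In \cite{ABN} uniqueness is proved for balls that are foliated by area-minimizing discs and are nearly Euclidean, thin or straight. A proof is also sketched for balls with such foliations in all directions. C\^arstea, Liimatainen and Tzou \cite{CLT} recover the two fundamental forms of a single minimal surface. Busch, Liimatainen, Salo and Tzou \cite{BLST} treat conformal perturbations of analytic metrics under an ampleness condition. The linearized problem, foliated Plateau problems and higher codimension are studied in \cite{GSUZ}, \cite{ALLS} and \cite{Ch}, respectively.

The closest work is that of C\^arstea, Lassas, Liimatainen and Tzou \cite{CLLT}. They determine three-manifolds that are foliated by minimal surfaces, which settles the conjecture of \cite{ABN} in an exterior formulation. They also prove rigidity of Einstein metrics under a non-trapping condition and $\pi_1(M,\partial M)=0$.

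For general smooth metrics, these global results assume that a well-behaved family of minimal surfaces fills the manifold. Theorems \ref{main} and \ref{emb} make no such assumption. They use more data than least areas, and this cannot be avoided.

\begin{rem}
Give the ball $\{r\le R\}$ the metric $dr^2+\tanh^2 r\,g_{S^2}$. The function $\log\cosh r$ is strictly convex, so there is no closed minimal surface and both theorems determine the whole ball. On the other hand, a least-area surface with embedded boundary has area at most $4\pi$. By the monotonicity formula it stays within a distance of $\partial M$ that is independent of $R$. For large $R$, enlarging the metric near the centre therefore changes none of these least areas. There is also no foliation by compact minimal surfaces, since its leaves would be calibrated.
\end{rem}

We make no claim about the region behind the horizon, or about dimensions above three.

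\subsection{Technical developments and discussion}

We use the higher-order linearization method of \cite{KLU,FO,LLLS}, as Ding, Liu and Zheng \cite{DLZ} do for mean field games. In both settings one inserts boundary data $\sum s_lf_l$ that respect a constraint, solves a Calder\'on problem at first order, and recovers the remaining unknowns at higher orders. Runge approximation and exponential solutions supply enough admissible inputs. Their constraint is the positivity of a density. Ours is that the entire boundary of a disc must lie on $\partial M$. This creates three difficulties.

The first is that there may be no known solution through a given point at which to linearize. We start from a tiny disc and push its boundary outward by a nonlinear exponential ansatz. In Euclidean space this is the Riemann--Hilbert method of Alarc\'on, Drinovec Drnov\v sek, Forstneri\v c and L\'opez \cite{AF,ADFL}, where the Weierstrass representation gives exact solutions. We borrow their oscillating spinor, and the idea of avoiding the core of a handle from \cite{DF}. The new step is the construction in a curved metric, where no such representation is available.

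The second is that the discs may be degenerate, and the data do not say which area belongs to which disc. Sard's theorem controls generic curves, but it does not exclude an open set of degenerate discs. We exclude this by a high-frequency computation. Near a nondegenerate disc, the recovery of the metric is close in content to \cite{CLT,CLLT}. We give a direct proof, in which the higher linearizations are organized by the contact forms of the unit sphere bundle, as in \cite{BGG}.

The third is that isometries found along different discs could disagree. We work in a space of germs, as in \cite{LU}. There we use the maximum principle for Theorem \ref{main}, and the degree theory of Tomi--Tromba and White \cite{TT,W89} for Theorem \ref{emb}.

Section \ref{sec2} treats the forward problem. Section \ref{sec3} contains the approximation results and the proof of Theorem \ref{exist}. The uniqueness theorems are proved in Section \ref{sec4}.

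\section{Local structure of the forward problem}\label{sec2}

Let $M'\supset M$ be obtained by adding a thin open collar, so that the outer parallel surfaces of $\partial M$ are strictly mean convex. A \emph{minimal disc} is a smooth minimal immersion $\D\to M'$. If its boundary lies in $M$, then the whole disc does, by the maximum principle. Spaces of smooth maps carry the $C^\infty$ topology. We use the standard fact that the normalized uniformizing maps of a smooth family of metrics on $\D$ are smooth up to the boundary, jointly with the parameters.

Let $\iota$ be a minimal disc with unit normal $\nu$, outer conormal $\eta$ and second fundamental form $A$. Its \emph{Jacobi fields} are the smooth solutions of
\[
LJ:=\Delta_{\iota^*g}J+qJ=0,\qquad q=|A|^2+\operatorname{Ric}(\nu,\nu).
\]
The \emph{nullity} is the dimension of the space of Jacobi fields vanishing on $\Sc$. The disc is \emph{nondegenerate} if its nullity is zero.

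A \emph{product chart} is a local diffeomorphism $\D\times(-\eps,\eps)\to M'$, with variables $(z,y)$, that equals $\iota$ at $y=0$. For an anchored disc we take a chart in $M$ that maps the side $\Sc\times(-\eps,\eps)$ into $\partial M$. Its restriction to the side may be any local diffeomorphism extending $\gamma$. Nearby anchored discs are then reparametrized graphs $y=u(z)$.

Write $z=e^{ix}$ on $\Sc$ and $f=u|_\Sc$. Along the boundary of a graph set
\[
\ell=|\partial_x\iota|,\qquad \sigma=\langle\partial_y,\nu\rangle>0,\qquad p=\ell\,\langle\partial_y,\eta\rangle ,
\]
where the inequality fixes the sign of $\nu$. Along a family of minimal graphs we have
\begin{equation}\label{first}
\frac{d}{ds}\operatorname{Area}=\int_\Sc p\,\dot f\,dx,\qquad\qquad \sigma^2+\frac{p^2}{\ell^2}=|\partial_y^\perp|^2 .
\end{equation}
Here $\partial_y^\perp$ is the part of $\partial_y$ normal to the boundary curve, so it depends only on $f$.

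\begin{thm}\label{chart}
Let $\iota$ be a minimal disc of nullity $d$. There are smooth maps $u(f,t)\in C^{2,1/2}(\D)$ and $e(f,t)\in\R^d$, defined near the origin of $C^{2,1/2}(\Sc)\times\R^d$, with the following properties.

(i) The small minimal graphs with boundary value $f$ are the $u(f,t)$ with $e(f,t)=0$. The nullity of such a graph is $\dim\ker\partial_te(f,t)$.

(ii) The normal velocities $J_i$ of $\partial_{t_i}u(0,0)$ form a basis of the Jacobi fields vanishing on $\Sc$. The functions $\zeta_i=\sigma\ell\,\partial_\eta J_i$ are linearly independent, and $\partial_fe_i(0,0)h=\int_\Sc\zeta_ih\,dx$.

(iii) Any finitely many Jacobi fields are the normal velocities at $s=0$ of a smooth finite-dimensional family $u(z,s)$ of minimal graphs.
\end{thm}

\begin{proof}
Let $\mathcal E(u)$ be the Euler--Lagrange expression of area, relative to the area measure of $\iota$. Then $\mathcal E'(0)v=-wL(wv)$ with $w=\langle\partial_y,\nu\rangle$. Let $k_1,\dots,k_d$ be an orthonormal basis of the Dirichlet kernel of this operator, and let $\Pi$ project onto its orthogonal complement. The map
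\[
u\mapsto\big(\Pi\mathcal E(u),\ u|_\Sc,\ (\langle u,k_i\rangle)_i\big)
\]
has invertible derivative at $0$. Let $u(f,t)$ be the preimage of $(0,f,t)$, and put $e_i=\langle\mathcal E(u),k_i\rangle$. This gives (i), and $J_i=wk_i$. The formula in (ii) is Green's identity, and the $\zeta_i$ are independent by unique continuation. By elliptic regularity $u(f,t)$ is smooth when $f$ is. It is also continuous in the $C^\infty$ topologies, and jointly smooth along smooth finite-dimensional families.

Put $F_0=\operatorname{span}\{\zeta_i\}$. Shrink the domain so that $\partial_fe|_{F_0}$ is everywhere onto. For each finite-dimensional space $F$ with $F_0\subset F\subset C^\infty(\Sc)$, the set
\[
\mathcal M_F=\{(f,t)\in F\times\R^d:\ e(f,t)=0\}
\]
is then a manifold. Its tangent space at the origin corresponds to the Jacobi fields with boundary values in $\sigma F$. This proves (iii).
\end{proof}

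When $d=0$ we call $f\mapsto u(f)$ a \emph{branch}, and we write $a(f)$ for its area.

\begin{lem}\label{symbol}
Consider a family of minimal graphs through $\iota$, with $\dot f=h$ and normal velocity $J$. Then $J|_\Sc=\sigma h$, and
\begin{equation}\label{pdot}
\dot p=\sigma\ell\,\partial_\eta J+\beta h=\sigma|D_x|(\sigma h)+\beta h+\zeta+r .
\end{equation}
Here $\zeta\in F_0$, $\int\zeta h\,dx=0$ and $\|r\|_{L^2}\le C\|h\|_{H^{-1/2}}$. The smooth function $\beta$ and the constant $C$ do not depend on the family.
\end{lem}

\begin{proof}
Let $\mathbf n$ be the outer unit normal of the side of the chart, and $m\,dx\,dy$ its area element. In the plane normal to the boundary curve one finds
\[
p=-m\langle\nu,\mathbf n\rangle,\qquad \sigma\ell=m\langle\eta,\mathbf n\rangle .
\]
For a variation field $V$, the normal varies by $-\nabla J+\nabla_{V^\top}\nu$. On $\Sc$ we have $V=h\partial_y$, and $\mathbf n$ is normal to the curve. This gives the first equality.

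Write $J=J'+J''+J'''$. Here $J'$ is the harmonic extension of $\sigma h$, the function $J'''$ is in the Dirichlet kernel of $L$, and $J''$ is orthogonal to that kernel. Since $LJ''=-qJ'$ and $J''|_\Sc=0$, we have $\|J''\|_{H^2}\le C\|J'\|_{L^2}\le C\|h\|_{H^{-1/2}}$. By uniformization, the map $J'|_\Sc\mapsto\ell\,\partial_\eta J'$ is $|D_x|$ modulo a smoothing operator. Finally, $\zeta=\sigma\ell\,\partial_\eta J'''$ is orthogonal to $h$ by Green's identity.
\end{proof}

\begin{lem}\label{dense}
(i) Nondegenerate discs are dense among anchored discs.

(ii) Fix a local diffeomorphism $\Sc\times(-1,1)\to\partial M$, and let $\gamma_f$ be the curve $y=f(x)$. Outside a meagre set of smooth $f$, every anchored disc with boundary $\gamma_f$ is nondegenerate. Up to parametrization, the nondegenerate discs bounded by the curves $\gamma_f$ lie on countably many branches.
\end{lem}

\begin{proof}
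(i) Suppose that a nonempty open set $\mathcal U$ consists of degenerate discs. Apply Theorem \ref{chart} at a member of $\mathcal U$ of least nullity $d\ge1$. At every point of $\mathcal M_F$ that represents a disc in $\mathcal U$, we must have $\partial_te=0$. So the fields $\partial_{t_i}$ are tangent to $\mathcal M_F$ there. In particular, for some $t_0>0$, the graphs $u(0,t)$ with $|t|\le t_0$ are minimal and belong to $\mathcal U$. Denote their boundary quantities by $p_t$ and $\sigma_t$.

Let $h$ be smooth and orthogonal to $F_0$, and take $F=F_0+\R h$. There is a curve $f(s)$ in $F$ with $f(0)=0$, $f'(0)=h$ and $e(f(s),0)=0$. Flowing along the $\partial_{t_i}$ gives $e(f(s),t)=0$ for $|t|\le t_0$ and small $s$. By \eqref{first} the area $a(s)$ of $u(f(s),t)$ does not depend on $t$, and
\begin{equation}\label{aa}
a'(0)=\int p_th\,dx,\qquad a''(0)=Q_t(h)+\int p_tf''(0)\,dx,\qquad Q_t(h):=\int\dot p_t\,h\,dx .
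\end{equation}
The first identity holds for every such $h$, so $p_t\in p_0+F_0$. Moreover $\partial_{t_i}p_t=\zeta_i$ at $t=0$. Hence there are small $t_\pm$ and $\zeta\ne0$ with $p_{t_\pm}=p_0\pm\zeta$. The second identity in \eqref{aa} now gives
\[
Q_{t_+}(h)+Q_{t_-}(h)=2Q_0(h).
\]
Let $h_k$ be the projection of $\cos kx$ orthogonal to $F_0$. By Lemma \ref{symbol}, applied at $u(0,t)$, we have $k^{-1}Q_t(h_k)\to\frac12\int\sigma_t^2dx$. Using \eqref{first} we obtain
\[
0=\int(\sigma_{t_+}^2+\sigma_{t_-}^2-2\sigma_0^2)\,dx=-2\int\zeta^2\ell^{-2}dx<0,
\]
a contradiction.

(ii) The space of immersions is second countable. So countably many charts from Theorem \ref{chart} cover all the discs in question, and countably many branches cover the nondegenerate ones. We may let $t$ range over a compact ball in each chart. The set of $f$ for which $e(f,\cdot)$ has a degenerate zero in that ball is relatively closed. By Sard's theorem it has measure zero in each affine space $f+F_0$. Hence it is nowhere dense.
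\end{proof}

\section{Runge approximation and oscillating minimal discs}\label{sec3}

\subsection{Runge approximation}

\begin{lem}\label{runge}
On a minimal disc, the value, gradient and trace-free Hessian of a Jacobi field can be prescribed at any finite set of points of $\D$.
\end{lem}

\begin{proof}
Extend $L$ to a larger disc on which $0$ is not a Dirichlet eigenvalue. If the claim fails, some nonzero distribution $P$ supported at the given points annihilates all smooth solutions on the larger disc. It has order at most two, and its second-order part is trace-free. Solve $Lv=P$ with zero Dirichlet data. By Green's identity the Neumann data of $v$ vanish too, so by unique continuation $v$ is supported at the given points. At a point of the support of $v$, the leading symbol of $Lv$ is a nonzero polynomial divisible by $|\xi|^2$. This contradicts the form of $P$.
\end{proof}

\begin{lem}\label{genpos}
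Let $\iota$ be a minimal disc, and let $Y\subset M'$ be a compact submanifold with $\iota(0)\notin Y$. Then $\iota$ is a limit of minimal discs that are transverse to $Y$ and have the same value at $0$.
\end{lem}

\begin{proof}
By Lemma \ref{runge}, choose one Jacobi field that is nonzero at $0$. Choose finitely many others that vanish at $0$ and have no common zero on $\iota^{-1}(Y)$. Take the family from Theorem \ref{chart}(iii), and restrict $s$ to the hypersurface $u(0,s)=0$. The evaluation map of the restricted family is a submersion near $\iota^{-1}(Y)\times\{0\}$. Now apply Sard's theorem.
\end{proof}

\subsection{Construction of oscillating discs}

The essential point of the next lemma is that the gain $\kappa$ does not depend on the disc.

\begin{lem}\label{push}
Let $\tau$ be smooth near a compact set $T\subset M$, with
\begin{equation}\label{mc}
d\tau\ne0,\qquad \tr\big(\nabla^2\tau|_{\ker d\tau}\big)>0\qquad\text{on }T .
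\end{equation}
Then there is $\kappa>0$ with the following property. Let $\iota:\D\to M$ be a minimal disc with $\iota(\Sc)\subset T\cap\{\tau=c\}$ and $d(\tau\circ\iota)\ne0$ on $\Sc$. Then there is a minimal disc $\iota'$ with $\iota'(0)=\iota(0)$ and $\tau\circ\iota'>c+\kappa$ on $\Sc$.
\end{lem}

\begin{proof}
\textbf{Step I.} We first construct small discs. Take $o\in T$ and an orthonormal frame at $o$ whose third vector is $\nabla\tau/|\nabla\tau|$. Write the corresponding normal coordinates as $\delta\xi$, with $\xi=(\xi',\xi_3)$. In the variables $\xi$, the metric $\delta^{-2}g$ is Euclidean up to $O(\delta^2)$. Let $P(\xi')$ be the harmonic quadratic form with
\[
|\nabla\tau|P(\xi')+\tfrac12\nabla^2\tau(\xi',\xi')=c_o|\xi'|^2 .
\]
By \eqref{mc} we have $c_o>0$. The implicit function theorem gives a minimal graph $\xi_3=\delta P+O(\delta^2)$ over $|\xi'|\le1$ that vanishes to first order at $0$, and whose boundary values differ from $\delta P$ by an affine function. On its boundary $\tau=\tau(o)+c_o\delta^2+O(\delta^3)$. For small $\delta$ this is at least $\tau(o)+2\kappa$, where $\kappa=\frac14\delta^2\min_Tc_o$.

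Parametrize this graph conformally by $\D$, with $0\mapsto o$ and the real axis tangent to the first frame vector. In normal coordinates the parametrization is $\delta(\text{inclusion}+O(\delta))$ in every $C^k$, and it depends smoothly on the frame. A smooth choice of frames along $\iota|_\Sc$ thus gives conformal minimal discs $v_x$ centred at $\iota(e^{ix})$. The tangent plane of $v_x$ at its centre differs from that of $\iota$. We shall fix $\delta$ in Step III, independently of $\iota$.

\step{II} We write the equations in spinor form. Parametrize $\iota$ conformally, keeping $\iota(0)$, and choose an orthonormal frame $\mathbf e(z):\R^3\to T_{\iota(z)}M$. Put $\Xi(z,\xi)=\exp_{\iota(z)}(\mathbf e(z)\xi)$ for small $\xi\in\R^3$. Trivialize $\Xi^*TM'$ by parallel transport of $\mathbf e(z)$ along rays in $\xi$. In this trivialization let $\Theta=d\Xi$, and let $\omega$ be the connection form.

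The quadratic map
\[
\mathcal N(\psi)=\big((\psi^1)^2-(\psi^2)^2,\ i((\psi^1)^2+(\psi^2)^2),\ 2\psi^1\psi^2\big)
\]
is a double covering from $\C^2\setminus0$ onto the nonzero null vectors of $\C^3$. The class $[\psi]\in\C P^1$ corresponds to the oriented real plane defined by $\mathcal N(\psi)$. We let $\mathfrak{so}(3,\C)$ act on $\C^2$ by the spin representation, so that $\mathcal N'(\psi)\omega\psi=\omega\mathcal N(\psi)$. Write $\mathbf e^{-1}\partial_z\iota=\mathcal N(\psi_*(z))$.

Let $N$ be a large integer and $\eps=N^{-1/2}$. We use functions of $x\in\R/2\pi\mathbb Z$ and of $W=t+i\varphi$, where $t\le0$ and $\varphi\in\R/2\pi\mathbb Z$. Set
\[
w=e^W,\qquad z=e^{\eps^2t+ix},\qquad D=\partial_W-\tfrac{i}{2}\eps^2\partial_x .
\]
Under the substitution $w=z^N$, the operator $D$ becomes $\eps^2z\partial_z$. For unknowns $\xi\in\R^3$ and $\psi\in\C^2$, put $G=(z,\xi)$ and
\begin{align*}
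\mathsf H&=\big(\bar D+\omega(\bar DG)\big)\Theta(DG),\\
\mathsf S&=\big(\bar D+\omega(\bar DG)\big)\psi,\\
\mathsf Y&=\Theta(DG)-z\mathcal N(\psi).
\end{align*}
The equation $\mathsf H=0$ says that $\Xi\circ G$ is harmonic, and $\mathsf Y=0$ makes it conformal. The expression $\mathsf H$ is real, because the connection is torsion-free. Since $\bar Dz=0$,
\begin{equation}\label{bianchi}
\big(\bar D+\omega(\bar DG)\big)\mathsf Y=\mathsf H-z\mathcal N'(\psi)\mathsf S .
\end{equation}
So $\mathsf H=\mathsf Y=0$ implies $\mathsf S=0$ wherever $\psi\ne0$. In particular $(\xi,\psi)=(0,\eps\psi_*(z))$ solves all three equations.

At $\eps=0$ there is another solution. Regard $v_x$ as a map into the slice $\{e^{ix}\}\times\R^3$, and put
\[
\xi_0=v_x(w^2),\qquad\psi_0=w\,\chi(x,w^2),\qquad \mathcal N(\chi(x,\cdot))=2e^{-ix}\Theta(\partial v_x).
\]
If $\chi$ is antiperiodic in $x$, we replace $v_x(\cdot)$ by $v_x(e^{ix}\,\cdot)$, which makes it periodic. The spinor $\chi$ never vanishes. By Step I,
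\begin{equation}\label{indep}
\chi(x,0)\text{ and }\psi_*(e^{ix})\text{ are linearly independent.}
\end{equation}

\step{III} We construct a formal solution
\begin{equation}\label{series}
\xi=\sum_{k\ge0}\eps^k\xi_k,\qquad \psi=\eps\psi_*(z)+\sum_{k\ge0}\eps^k\psi_k .
\end{equation}
Let $\mathcal B^m_\beta=e^{\beta t}C^{m,1/2}$ be the weighted H\"older space on the half-cylinder, with $\frac12\le\beta\le\frac34$. Let $\Pi$ restrict a function to $t=0$ and subtract its mean in $\varphi$. We first solve
\begin{equation}\label{det}
\mathsf H=0,\qquad\mathsf S=0,\qquad\Pi\operatorname{Im}\mathsf Y=0 .
\end{equation}
For fixed $x$, let $\mathcal L_x$ be the linearization of \eqref{det} at $\eps=0$ and $(\xi_0,\psi_0)$. It maps $\mathcal B^6_\beta\times\mathcal B^5_\beta$ to $\mathcal B^4_\beta\times\mathcal B^4_\beta\times\Pi\mathcal B^5_\beta$. It differs by $O(\delta^{1/2})$ in norm from
\[
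(\dot\xi,\dot\psi)\mapsto\big(\partial_W\partial_{\bar W}\dot\xi,\ \partial_{\bar W}\dot\psi,\ -\tfrac12\partial_\varphi\dot\xi|_{t=0}\big).
\]
This bound is independent of $\iota$. Indeed, at $\eps=0$ only the restrictions of $\Theta$ and $\omega$ to a slice $\{z=e^{ix}\}$ occur, and these are the coframe and connection form of $M'$ in normal coordinates.

The model operator has a right inverse, bounded uniformly in $\beta$. For the Laplacian, integrate the zero Fourier mode twice from $t=-\infty$, and solve the Dirichlet problem for the other modes. This uses $0<\beta<1$. For $\partial_{\bar W}$, apply $\partial_W$ to a solution of the Poisson equation. Likewise,
\begin{equation}\label{iso}
Y\mapsto(\partial_{\bar W}Y,\ \Pi\operatorname{Im}Y)
\end{equation}
is an isomorphism from $\mathcal B^5_{1/2}$ onto $\mathcal B^4_{1/2}\times\Pi\operatorname{Im}\mathcal B^5_{1/2}$. The reason is that a holomorphic function of $w$ vanishing at $0$ is determined freely and uniquely by $\Pi\operatorname{Im}Y$. Now fix $\delta$ so small that $\mathcal L_x$ has a right inverse given by a Neumann series, and that \eqref{iso} stays injective when $\omega(\partial_{\bar W}\xi_0)$ is added to $\partial_{\bar W}$. The right inverse is smooth in $x$.

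Choose $\frac34=\beta_0>\beta_1>\dots>\frac12$. For $k\ge1$, the coefficient of $\eps^k$ in \eqref{det} has the form $\mathcal L_x(\xi_k,\psi_k)+R_k$, where $R_k$ is built from earlier terms. Since $(0,\eps\psi_*)$ is an exact solution, every term of $R_k$ contains a decaying factor, and the remaining factors grow at most polynomially in $t$. Thus $R_k$ has weight $\beta_k$. By induction we obtain $(\xi_k,\psi_k)\in\mathcal B^6_{\beta_k}\times\mathcal B^5_{\beta_k}$, smooth in $x$.

The whole series $\mathsf Y$ then vanishes. Otherwise, by \eqref{bianchi} and \eqref{det}, its first nonzero coefficient would lie in the kernel of the perturbed operator \eqref{iso}.

\step{IV} We pass to an approximate disc. Fix a large number $m$. Truncate the sums in \eqref{series} at a sufficiently high order, and substitute $w=z^N$. Multiply the truncated sums by a cutoff equal to $1$ for $|z|\ge\frac34$ and to $0$ for $|z|\le\frac12$. The resulting map $U=\Xi\circ G$ equals $\iota$ for $|z|\le\frac12$, and
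\begin{equation}\label{approx}
\Theta(\partial_zG)=\mathcal N(\psi/\eps)+O(N^{-m}),\qquad\nabla_{\bar z}\partial_zU=O(N^{-m})\qquad\text{in }C^3(\D).
\end{equation}
From now on $N$ is large depending on $m$, while the constants $C,c_0,C_0$ are independent of both $m$ and $N$. This is possible because the higher terms of \eqref{series} carry extra powers of $\eps$. We have $\|G\|_{C^6}\le N^C$. We can also write $\psi=\eps\mathsf a+w\mathsf b$, where $\mathsf b$ is $\chi(x,w^2)$ times the cutoff, and
\[
\mathsf a=\psi_*(z)+O(|w|^{1/2}),\qquad |d\mathsf a|+|d\mathsf b|+|dG|\le C(1+N|w|^{1/2}).
\]

We claim that $|\psi|\ge c_0(\eps+|w|)$. For $|w|\le\eps^{3/2}$ the term $\eps\mathsf a$ dominates, and for $|w|\ge\eps^{1/2}$ the term $w\mathsf b$ does. In between, $w\to0$ and $|z|\to1$ uniformly, so \eqref{indep} applies. By \eqref{approx}, $U$ is therefore an immersion, with $|\partial_zU|$ bounded below. Its mean curvature and its deviation from conformality are $O(N^{C-m})$.

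Up to the same error, the normal of $U$ is a smooth function of $[\psi]$. From $d\psi=\eps\,d\mathsf a+w\,d\mathsf b+\mathsf b\,dw$ we get
\[
\frac{|\psi\wedge d\psi|}{|\psi|^2}\le C\Big(1+N|w|^{1/2}+\frac{N\eps|w|}{\eps^2+|w|^2}\Big).
\]
Multiply the Jacobi operator of $U$ by the area density. The result is $\Delta+V$, with the Euclidean Laplacian, plus an operator with coefficients $O(N^{C-m})$. The bounds above give $|V|\le C_0\mu$, where
\[
\mu=\Delta\phi_1=4+N^2|z|^{N-2}+\frac{4N^3|z|^{2N-2}}{(1+N|z|^{2N})^2},\qquad \phi_1=|z|^2+|z|^N+\log(1+N|z|^{2N}).
\]
Although $\mu$ is as large as $N^2$, we have $0\le\phi_1\le2+\log(1+N)$.

\step{V} We prove a Carleman estimate. Let $h$ be smooth, with compact support in $\{0<|z|<1\}$. For every smooth real weight $\phi$ on this set,
\begin{equation}\label{horm}
\int(\Delta\phi)|h|^2e^\phi\le4\int|\partial_{\bar z}h|^2e^\phi ,
\end{equation}
and the same holds with $\partial_z$. This classical inequality \cite{Ho} follows from $[B^*,B]=\frac14\Delta\phi$ for $B=\partial_{\bar z}-\frac12\partial_{\bar z}\phi$.

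The first two summands of $\mu$ have harmonic logarithms, and the third satisfies $\Delta\log\mu_3=-2\mu_3$. By convexity, $\Delta\log\mu\ge\sum_i(\mu_i/\mu)\Delta\log\mu_i\ge-2\mu$. Take $\phi=\Lambda\phi_1+\log|z|^2$. Apply \eqref{horm} first to $\partial_zh$ with weight $\phi$, and then to $h$ with weight $\phi+\log\mu$. This gives
\[
\int|\Delta h|^2e^\phi\ge4\Lambda\int\mu|\partial_zh|^2e^\phi\ge\Lambda(\Lambda-2)\int\mu^2|h|^2e^\phi .
\]
With $\Lambda=C_0+3$ the potential is absorbed. Since $e^{\Lambda\phi_1}\le N^C$, we obtain
\[
\|\,|z|h\|_{L^2}\le N^C\|\,|z|(\Delta+V)h\|_{L^2}.
\]

By duality, for H\"older continuous $F$ vanishing near $0$, there is a solution $y$ of $(\Delta+V)y=F$ in the punctured disc, linear in $F$, with $\|y/|z|\|_{L^2}\le N^C\|F/|z|\|_{L^2}$. The condition $y/|z|\in L^2$ makes the singularity removable, as one sees by inserting cutoffs at scale $r\to0$. It also forces $y(0)=0$.

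For general $F$, first solve the equation on a small fixed disc about $0$, where $V$ does not depend on $N$. Subtract a multiple of a positive homogeneous solution to make the value at $0$ vanish, and cut off. This reduces the problem to the previous case. Let $\D'=\{|z|\le1-N^{-2}\}$. Extension from $\D'$ and interior Schauder estimates now give a right inverse
\[
\mathcal R:C^{0,1/2}(\D')\to C^{2,1/2}(\D'),\qquad \|\mathcal R\|\le N^C,\qquad(\mathcal RF)(0)=0 .
\]

\step{VI} We correct $U$. The normal graph of $y$ over $U|_{\D'}$ is minimal precisely when $(\Delta+V)y=\mathcal Q(y)$, for a nonlinear operator $\mathcal Q:C^{2,1/2}\to C^{0,1/2}$. On a ball of radius $N^{-C}$ it satisfies
\[
\|\mathcal Q(0)\|\le N^{C-m},\qquad\|\mathcal Q(y)-\mathcal Q(\tilde y)\|\le N^C\big(N^{-m}+\|y\|+\|\tilde y\|\big)\|y-\tilde y\| .
\]
Choose first $m$ and then $N$ large. Then $\mathcal{RQ}$ is a contraction on the ball of radius $N^{-m/2}$. Its fixed point gives a minimal immersion that sends $0$ to $\iota(0)$. On $\partial\D'$ we have $|w|\to1$, and the immersion is within $o(1)$ of $v_x(w^2)$. So $\tau>c+\kappa$ there. By interior regularity, a slightly smaller disc is smooth after reparametrization. This is $\iota'$.
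\end{proof}

\subsection{Proof of Theorem \ref{exist}}

A function is \emph{strictly $2$-convex} if its Hessian has positive trace on every $2$-plane. Such a function is strictly subharmonic on minimal surfaces, and it satisfies \eqref{mc} away from its critical points. Its nondegenerate critical points have index $0$ or $1$. The set $K$ below is a version of the core of Harvey and Lawson \cite{HL}.

\begin{lem}\label{rho}
The set $K=M\setminus E$ is compact and disjoint from $\partial M$. Moreover:

(i) If $\varphi$ is strictly $2$-convex near a point of $K$, then $\varphi|_K$ has no local maximum at that point.

(ii) There is a continuous $\rho:M\to[0,1]$ with $\{\rho>0\}=E$ and $\{\rho=1\}=\partial M$, which is a smooth, strictly $2$-convex Morse function on $E$. Near $\partial M$ it is a function of the distance to $\partial M$ with nonzero derivative. One may require a given point of $E$ to be noncritical.
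\end{lem}

\begin{proof}
Let $\mathcal F$ be the set of smooth $f\ge0$ on $M$ that are strictly $2$-convex on $\{f>0\}$. It is closed under sums. A rapidly convergent series therefore gives $f\in\mathcal F$ whose zero set $K_0$ is the common zero set of $\mathcal F$. Fix a smooth convex function $\vartheta$ that vanishes on $(-\infty,0]$ and is positive on $(0,\infty)$. For large $C$, the function $b=e^{-C\operatorname{dist}(\cdot,\partial M)}-1$ is strictly $2$-convex near $\partial M$. Hence $\vartheta(b+\eps)\in\mathcal F$ for small $\eps$, and $K_0\cap\partial M=\emptyset$.

We prove (i) for $K_0$. Suppose that it fails at $o$. Subtract from $\varphi$ a constant and $\operatorname{dist}(o,\cdot)^4$. We may then assume that $\varphi$ is strictly $2$-convex on a small closed ball $B$ about $o$, that $\varphi(o)>0$, and that $\varphi<0$ on $K_0\cap\partial B$. Let $\chi\ge0$ be supported inside $B$ and equal to $1$ near $K_0\cap B\cap\{\varphi\ge0\}$. The part of the support of $\chi\vartheta(\varphi)$ where $\chi$ is not locally $1$ is compact in $\{f>0\}$. So $Cf+\chi\vartheta(\varphi)\in\mathcal F$ for large $C$. This function is positive at $o$, a contradiction.

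Next we show that $K_0=K$. By the maximum principle, $f$ vanishes on closed minimal surfaces, and each component of $\{f>0\}$ meets $\partial M$. Thus $K\subset K_0$. For the converse, embed $M$ in a closed manifold. We use two known facts about mean curvature flow.
\begin{itemize}
\item The level set flow of $M$ contains every weak set flow that starts in $M$. A closed family of sets is a weak set flow if, at a first contact with a smoothly moving compact domain, the outward velocity of that domain is at least the outward component of its mean curvature vector \cite{HeW}.
\item The level set flow of $M$ decreases to a compact set $K_\infty$ in the interior of $M$. This set is empty, or its frontier is a finite union of closed minimal surfaces \cite[\S11]{W00}.
\end{itemize}
The constant family $K_0$ is a weak set flow. Indeed, at a first contact the velocity is nonnegative. The outward component of the mean curvature vector is nonpositive, by (i) applied to $e^{Cd}$, where $d$ is the signed distance that is positive inside the domain. Hence $K_0\subset K_\infty$. Every path from $K_0$ to $\partial M$ thus meets a closed minimal surface, so $K_0\subset K$.

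For (ii), replace $f$ in a collar by a regularized maximum of $f$ and $C'b+1+\max f$, with $C'$ large, and rescale. Then make a Morse perturbation away from $\partial M$ that is small in the strong $C^2$ topology of $E$.
\end{proof}

We now prove Theorem \ref{exist}. By Meeks and Yau \cite{MY}, a simple closed curve in $\partial M$ that is contractible in $M$ bounds an embedded least-area disc. This covers the points of $\partial M$. So let $o\in E\setminus\partial M$. Choose $\rho$ with $d\rho(o)\ne0$, and extend it to $M'$ as a monotone function of the signed distance to $\partial M$. All discs below send $0$ to $o$.

\step{I} We cross regular levels. Let $\tau$ be continuous on $M'$, with $\tau(o)<c_1<c_2$. Assume that $T=\tau^{-1}[c_1,c_2]$ satisfies the hypotheses of Lemma \ref{push}. We claim that if some disc has $\tau>c_1$ on its boundary, then some disc has $\tau>c_2$ on its boundary.

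Suppose that $\tau\circ\iota>c$ on $\Sc$, where $c\in[c_1,c_2]$. Choose a regular value $c'\in[c_1,c_2]$ of $\tau\circ\iota$ with $c-\kappa/2<c'<\min_\Sc\tau\circ\iota$. One of the circles of this level surrounds $0$. The disc that it bounds lies in $M$, and Lemma \ref{push} replaces it by a disc with $\tau>c+\kappa/2$ on the boundary. Finitely many repetitions prove the claim.

\step{II} We cross a critical value $c>\rho(o)$ of $\rho$. We describe the construction at one critical point; it is carried out at all critical points of that level at once. Let $\lambda_1\le\lambda_2\le\lambda_3$ be the eigenvalues of the Hessian, so that $\lambda_1+\lambda_2>0$. If $\lambda_1>0$, let the core $Y$ be the point itself. If $\lambda_1<0$, let $Y$ be a short geodesic segment through it in the negative eigendirection. Let $r$ be the distance to $Y$. In the second case let $l$ be the Fermi coordinate along $Y$. We may assume that near the critical point
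\[
\rho=c+\tfrac12\lambda_1r^2\qquad\text{or}\qquad\rho=c+\tfrac12(\lambda_1l^2+\lambda_2r^2),
\]
respectively. To arrange this, interpolate between $\rho$ and the model in a tiny ball, using a logarithmic cutoff. The Hessian stays close to a convex combination of the two Hessians at the critical point, and the gradient stays relatively close to the corresponding linear field. All these combinations are nondegenerate and strictly $2$-convex, so no critical point is created.

Let $\chi$ be a cutoff equal to $1$ near the critical point. Take its support so small that it misses $o$ and lies where the model is valid and $r<1$. Take $\eps>0$ so small that $[c-2\eps,c+2\eps]\subset(\rho(o),1)$ contains no other critical value, and that $\chi=1$ near $Y\cap\{\rho\ge c-2\eps\}$. For $a>0$ put
\[
\tau=\max(\rho+a\chi\log r,\ c-2\eps).
\]
This function is continuous, and the slab $\tau^{-1}[c-\eps,c+\eps]$ misses $Y$.

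For small $a$, condition \eqref{mc} holds on this slab. Where $\chi$ is not locally $1$, this follows because $\tau$ is $C^2$-close to $\rho$. Where $\chi=1$ and $\lambda_1>0$, the level sets are small geodesic spheres. Suppose that $\chi=1$ and $\lambda_1<0$. Let $e_r$ and $e_\theta$ be the radial and angular unit vectors, parallel along geodesics normal to $Y$. Since $Y$ is a geodesic,
\[
\nabla^2\log r=r^{-2}(e_\theta\otimes e_\theta-e_r\otimes e_r)+O(1).
\]
Also $d\tau(e_r)=\lambda_2r+a/r$ and $d\tau(e_\theta)=O(|l|r)$. So $d\tau\ne0$, and the unit normal $n$ of a level set has $n_r^2\ge n_\theta^2$. Therefore
\[
\tr(\nabla^2\tau|_{n^\perp})=\tr(\nabla^2\rho|_{n^\perp})+ar^{-2}(n_r^2-n_\theta^2)+O(a)>0 .
\]

Now take a disc with $\rho>c-\eps$ on its boundary. By Lemma \ref{genpos} we can make it transverse to $Y$. After shrinking it slightly, its boundary misses $Y$. For small $a$ we then have $\tau>c-\eps$ on that boundary. Step I gives a disc with $\tau>c+\eps$ on its boundary, and hence with $\rho>c+\eps$ there.

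\step{III} The small disc at $o$ from the proof of Lemma \ref{push} has $\rho>\rho(o)$ on its boundary. Only finitely many critical values exceed $\rho(o)$. Steps I and II therefore produce a disc with $\rho>1$ on its boundary. Make it transverse to $\partial M$ by Lemma \ref{genpos}, and cut it along a circle of the preimage of $\partial M$ that surrounds $0$. The result is an anchored disc through $o$. \qed

\section{Recovery of the manifold and the metric}\label{sec4}

Let $\G$ be the space of germs of local isometries from $M_1$ to $M_2$, with the sheaf topology. Local isometries are understood to be local diffeomorphisms of manifolds with boundary. Two of them that have the same germ at one point of a connected open set agree on that set. So $\G$ is a Hausdorff three-manifold with boundary, and the source and target maps $\G\to M_j$ are local diffeomorphisms. Two lifts to $\G$ of a map from a connected space coincide if they agree at one point. A continuous lift over a compact subset of a manifold extends to a neighbourhood of that subset.

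At a point $o\in\partial M$ there is at most one germ that fixes $\partial M$ pointwise. When it exists we denote it by $\mathbf 1_o$. We say that an anchored disc $\iota$ in $M_1$ \emph{lifts} if there is a continuous $\tilde\iota:\D\to\G$ over $\iota$ with $\tilde\iota(z)=\mathbf 1_{\iota(z)}$ for $z\in\Sc$.

\subsection{Higher-order linearization}

We use the following solution of the two-dimensional Calder\'on problem \cite[Theorem 1.1]{CLT}; see also \cite{IUY}.

\begin{thm}[C\^arstea--Liimatainen--Tzou]\label{cald}
Let $h_1,h_2$ be smooth metrics on $\D$ that induce the arclength $dx$ on $\Sc$, and let $q_1,q_2$ be smooth functions. Assume that $0$ is not a Dirichlet eigenvalue of $\Delta_{h_j}+q_j$, and that the two Dirichlet-to-Neumann maps agree. Then there are a diffeomorphism $\phi$ of $\D$ fixing $\Sc$ pointwise and a smooth $\lambda>0$ with $h_1=\lambda\phi^*h_2$ and $q_1=\lambda^{-1}\phi^*q_2$.
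\end{thm}

\begin{lem}\label{local}
Let $\iota_j$ be nondegenerate anchored discs in $M_j$ with the same boundary. Take product charts that agree on the side. If the areas of the two branches satisfy $a_1(f)=a_2(f)$ for all smooth $f$ near $0$, then $\iota_1$ lifts.
\end{lem}

\begin{proof}
\textbf{Step I.} We begin with the first linearization. By \eqref{first}, $p_1(f)=p_2(f)$. Differentiate at any small $f$ in the direction $h=e^{ikx}$, extending by complex linearity. By \eqref{pdot},
\[
e^{-ikx}\dot p_j=k\sigma_j^2-i\sigma_j\sigma_j'+\beta_j+o(1)\quad\text{in }L^2,\qquad k\to\infty .
\]
Hence $\sigma_1=\sigma_2$ and $\beta_1=\beta_2$, and so the maps $J|_\Sc\mapsto\ell_j\partial_\eta J$ agree. Rescale the induced metrics conformally so that $\ell_j=1$, and divide the potentials by the same factors. Theorem \ref{cald} gives a conformal map $\phi_f$ between the two graphs. It fixes $\Sc$ and identifies Jacobi fields with equal boundary values.

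Now insert
\[
f=\sum_{l=1}^ns_lf_l ,
\]
with $s$ in a small ball $B\subset\R^n$, and put $Z=\D\times B$. Reparametrize the graphs in $M_2$ by $\phi_f$, which is smooth in $s$. We obtain smooth maps $X_j:Z\to M_j$ that agree on $\Sc\times B$. On each slice $\D\times\{s\}$ they are minimal immersions that induce the same conformal structure. Equality of the Jacobi fields means that
\begin{equation}\label{alpha}
\alpha:=\langle dX_1,\nu_1\rangle=\langle dX_2,\nu_2\rangle\qquad\text{on }Z .
\end{equation}

By Lemma \ref{runge} and compactness, choose the $f_l$ so that at every point of $\D$ their Jacobi fields realize all $2$-jets allowed by $LJ=0$. Shrink $B$. The map that sends $(z,s)$ to the $2$-jet of the slice at $X_1(z,s)$ is then a submersion into the manifold of $2$-jets of minimal surfaces. In particular $(X_1,\nu_1)$ is a submersion into the unit sphere bundle. Along its fibres the second fundamental form takes an open set of values.

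\step{II} The second linearization is the exterior derivative of \eqref{alpha}. Choose oriented orthonormal frames $(e_1,e_2)$ tangent to the slices of $X_j$, and put
\[
\theta_j=\langle dX_j,e_1+ie_2\rangle,\qquad\pi_j=\langle\nabla\nu_j,e_1-ie_2\rangle,\qquad\varrho_j=\langle\nabla e_1,e_2\rangle .
\]
The connection is torsion-free, so
\begin{equation}\label{struct}
d\alpha=\operatorname{Re}(\pi_j\wedge\theta_j),\qquad d\theta_j=-i\varrho_j\wedge\theta_j-\bar\pi_j\wedge\alpha .
\end{equation}
On a slice we have $\alpha=0$ and $\pi_1=\varkappa\theta_1$, where $\varkappa\in\C$ represents the trace-free second fundamental form. By conformality, $\theta_2$ is a complex multiple of $\theta_1$ on a slice.

The form $\alpha$ and the real and imaginary parts of $\theta_1,\pi_1$ are linearly independent. So $d\alpha$ has rank four. By \eqref{struct}, the real and imaginary parts of $\theta_j,\pi_j$ span the same space for $j=1,2$, namely the space of contractions of $d\alpha$. Hence
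\[
\theta_2=a\theta_1+b\pi_1+a'\bar\theta_1+b'\bar\pi_1 ,
\]
and the submersions $(X_j,\nu_j)$ have the same local fibres. Near an interior point, we may choose the frames as functions of $(X_j,\nu_j)$, since this only multiplies the coefficients by unimodular factors. The coefficients are then constant on the fibres. Restriction to slices gives $a'+b'\bar\varkappa=0$, and $\varkappa$ is not constant on a fibre. Thus $a'=b'=0$. By continuity,
\[
\theta_2=a\theta_1+b\pi_1\quad\text{on all of }Z,\qquad(a,b)\ne(0,0).
\]

\step{III} One more differentiation shows that $b=0$. At a point of $\Sc\times B$, choose a real vector $v$ with $\alpha(v)=\theta_1(v)=0$ and $\pi_1(v)\ne0$. Then $dX_1v=0$, so $v$ is tangent to $\Sc\times B$ by transversality. It follows that $dX_2v=0$. Hence $b=0$ on $\Sc\times B$.

Where $a\ne0$, put $\lambda=b/a$. By \eqref{struct}, the identity $\theta\wedge d\theta\wedge\alpha=0$ holds for $\theta=\theta_1$ and for $\theta=\theta_2/a=\theta_1+\lambda\pi_1$. Subtracting gives
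\[
d\lambda\wedge\theta_1\wedge\pi_1\wedge\alpha=\lambda\,\Omega
\]
with a smooth $4$-form $\Omega$. Contract this with a $(0,1)$-vector of a slice, which annihilates $\theta_1$, $\pi_1$ and $\alpha$. We obtain $\bar\partial\lambda=c\lambda$ on the slice, with $c$ smooth. So $\lambda$ is locally a holomorphic function times a smooth nonvanishing factor. As $\lambda=0$ on $\Sc$, it vanishes near $\Sc$. Since $a\ne0$ at every zero of $b$, the set of points of the slice near which $b$ vanishes identically is open and closed. Therefore $b=0$.

\step{IV} We now have $\theta_2=a\theta_1$ with $a\ne0$. So $X_1$ and $X_2$ are submersions with the same kernel, and locally $X_2=\Phi\circ X_1$ for a unique local diffeomorphism $\Phi$. At boundary points $\Phi$ fixes $\partial M$. From $X_j^*g_j=\alpha^2+|\theta_j|^2$ we get $\Phi^*g_2(\nu_1,\cdot)=g_1(\nu_1,\cdot)$. Along a fibre of $X_1$, the vector $\nu_1$ fills an open subset of the unit sphere. Hence $\Phi^*g_2=g_1$. The germs of these maps along $s=0$ form the lift.
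\end{proof}

\begin{lem}\label{all}
If $\mathcal A_{g_1}=\mathcal A_{g_2}$, then every anchored disc in $M_1$ lifts. If $\mathcal A^{\mathbf e}_{g_1}=\mathcal A^{\mathbf e}_{g_2}$, then every embedded anchored disc lifts. In both cases $\mathbf 1_o$ exists for every $o\in\partial M$.
\end{lem}

\begin{proof}
Embeddedness is an open condition, so one argument covers both cases.

\step{I} We show that the discs that lift are dense. By Lemma \ref{dense}(i), it suffices to find one on any branch in $M_1$, defined on an arbitrarily small open set $\mathcal O\subset C^\infty(\Sc)$. For $f\in\mathcal O$, the number $a_1(f)$ is the area of an anchored disc in $M_2$ with boundary $\gamma_f$. By Lemma \ref{dense}(ii), $\mathcal O$ is covered by a meagre set and countably many sets $\{a_1=a_{2,i}\}$, where the $a_{2,i}$ are the areas of branches in $M_2$. Each of these sets is closed in an open set. By Baire's theorem one of them has an interior point, and Lemma \ref{local} applies there.

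Every point of $\partial M$ lies on an embedded anchored disc \cite{MY}. So $g_1=g_2$ on $T\partial M$ at a dense set of points, and hence everywhere. For $o\in\partial M$, let $I_o:T_oM_1\to T_oM_2$ be the isometry that fixes $T_o\partial M$ and matches the inner normals.

\step{II} We pass to the limit by Cartan development. Embed $M_2$ in a closed Riemannian three-manifold $\hat M_2$. A path $c$ in $M_1$ starting at $o\in\partial M$ determines a path $\hat c$ in $\hat M_2$ starting at $o$, through the equation
\[
\hat c'(t)=I(t)c'(t),\qquad I(t)=\hat P_t\,I_o\,P_t^{-1}.
\]
Here $P_t$ and $\hat P_t$ are the parallel transports along $c$ and $\hat c$. If $c$ has a lift to $\G$ starting at $\mathbf 1_o$, then $\hat c(t)$ and $I(t)$ are the value and the differential of the lifted germ.

Let $X:\D\times B\to M_1$ be a smooth family of graphs $u(z,s)$ in the chart of an anchored disc. The graphs need not be minimal. Develop the paths $t\mapsto X(1+t(z-1),s)$ up to $t=1$. This gives a smooth map $\hat X$ into $\hat M_2$ and a smooth field of linear isometries $I$. Both depend continuously on $X$ in $C^\infty$. If the slice at $s_0$ is a disc that lifts, then its lift extends to nearby slices. On that slice we therefore have
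\begin{equation}\label{dev}
d\hat X=I\circ dX,\qquad\hat X\in M_2,\qquad\hat X=X\ \text{ for }z\in\Sc ,
\end{equation}
where $d$ includes the derivatives in $s$.

In fact \eqref{dev} holds on every minimal slice of the class considered. By Step I there are graphs $u_k\to u(\cdot,s_0)$ that lift. Apply \eqref{dev} to the families $u(z,s)+u_k(z)-u(z,s_0)$, and let $k\to\infty$.

Finally, let $\iota$ be any disc of the class. By Lemma \ref{runge} and Theorem \ref{chart}(iii), it belongs to a family of minimal graphs for which $X$ is a submersion. Then \eqref{dev} holds on the whole family. So locally $\hat X=\Phi\circ X$ with $d\Phi=I$. These local isometries take values in $M_2$ and fix $\partial M$, and their germs lift $\iota$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\step{I} We construct a local isometry $\Phi:E_1\to M_2$ that fixes $\partial M$. Take $\rho$ on $M_1$ from Lemma \ref{rho}. Call $c\in[0,1)$ \emph{good} if such a map exists on $\{\rho>c\}$. The map is then unique, because $\rho$ has no interior local maximum in $E_1$, so that each component of $\{\rho>c\}$ meets $\partial M$. Values near $1$ are good, since the section $o\mapsto\mathbf 1_o$ extends to a neighbourhood of $\partial M$. By uniqueness, the infimum $c$ of the good values is good.

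Suppose that $c>0$, and let $\rho(o)=c$. By Theorem \ref{exist} and Lemma \ref{all}, there is an anchored disc $\iota$ with $\iota(0)=o$ and with a lift $\tilde\iota$. The function $\rho\circ\iota$ is strictly subharmonic where it is positive. Hence every component of $\{\rho\circ\iota>c\}$ meets $\Sc$, and $0$ lies in the closure of this set. By the first property, $\tilde\iota(z)$ is the germ of $\Phi$ at $\iota(z)$ throughout this set.

Represent $\tilde\iota(0)$ by a local isometry $\Phi_o$ on a neighbourhood $B_o$ of $o$. The point $o$ is regular, or critical of index at most one. By the Morse lemma, we may assume that $B_o\cap\{\rho>c\}$ is connected and dense in $B_o\cap\{\rho\ge c\}$. By the second property, $\Phi_o$ and $\Phi$ have the same germ at some point of $B_o\cap\{\rho>c\}$. So they agree on all of it.

The germs of the maps $\Phi_o$ thus extend $\Phi$ to a continuous section of $\G$ over the compact set $\{\rho\ge c\}$. This section extends to a neighbourhood, which contradicts the choice of $c$. Hence $c=0$.

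\step{II} We show that $\Phi(E_1)\subset E_2$. Let $K_2=M_2\setminus E_2$. If $\Phi^{-1}(K_2)$ is nonempty, then $\rho$ attains a maximum on it, at an interior point $o$. Compose $\rho$ with a local inverse of $\Phi$. The result is strictly $2$-convex, and its restriction to $K_2$ has a local maximum at $\Phi(o)$. This contradicts Lemma \ref{rho}(i).

\step{III} By symmetry there is a local isometry $\Psi:E_2\to E_1$ that fixes $\partial M$. Both compositions are the identity near $\partial M$, and each component of $E_j$ meets $\partial M$. So $\Psi=\Phi^{-1}$. If $E_1=M_1$, then $E_2$ is compact and open in $M_2$, and hence equals $M_2$. \qed

\subsection{Proof of Theorem \ref{emb}}

The discs of Section \ref{sec3} need not be embedded, so we argue topologically. We use two facts about a strictly mean convex ball without closed minimal surfaces. They are due to White \cite{W87,W89,W09}, and are stated in this setting in \cite[\S2]{HoW}.
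\begin{itemize}
\item[(a)] If the boundaries of a sequence of embedded anchored discs converge smoothly to an embedded curve, then a subsequence converges smoothly to an embedded anchored disc.
\item[(b)] A sufficiently small, nearly circular curve in the boundary bounds exactly one embedded minimal disc.
\end{itemize}
The disc in (b) is the least-area disc of \cite{MY}. By the monotonicity formula it has small diameter. By Lemma \ref{all}, the set $S=\{\mathbf 1_o:o\in\partial M\}$ is a sphere, and it is a component of $\partial\G$. Let $\G_0$ be the component of $\G$ that contains it.

\step{I} We show that $[S]=0$ in $H_2(\G_0;\mathbb Z_2)$. Choose a smooth isotopy of closed discs $A_t\subset\partial M$, $0\le t\le1$, constant near both ends. Let $A_0$ and the complement of $A_1$ be small round discs. By (a), the pairs $(t,\Sigma)$, with $\Sigma$ an embedded minimal disc in $M_1$ bounded by $\partial A_t$, form a compact set.

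Hence there are finitely many vector fields on $\partial M$ with the following property: at every such pair, $\partial_fe$ in Theorem \ref{chart} is onto on the span of their normal components. Move $A_t$ by the flows of these fields. This gives discs $A_{t,s}$, with $s$ in a ball $B$. If $B$ is small, then
\[
\mathcal W=\{(t,s,\Sigma):\ 0<t<1,\ s\in B,\ \Sigma\text{ an embedded minimal disc},\ \partial\Sigma=\partial A_{t,s}\}
\]
is a manifold of the same dimension as $(0,1)\times B$. Its projection to $(0,1)\times B$ is proper, by (a).

The lift of $\Sigma$ and the copy of $A_{t,s}$ in $S$ form a cycle. Its class $\mathbf c\in H_2(\G_0;\mathbb Z_2)$ is locally constant on $\mathcal W$, because lifts are unique and extend to nearby discs.

For $t$ near $0$ there is exactly one $\Sigma$, by (b). It lies in a small half-ball on which a germ $\mathbf 1_o$ is represented, so $\mathbf c=0$. The open and closed subset $\{\mathbf c=0\}$ of $\mathcal W$ therefore projects with degree one modulo $2$. In particular it contains points with $t$ near $1$. There the same half-ball argument, applied to the complement of $A_{t,s}$, gives $\mathbf c=[S]$. Thus $[S]=0$.

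\step{II} By the exact sequence of the pair, the nonzero class of $S$ in $H_2(\partial\G_0;\mathbb Z_2)$ is the boundary of an element of $H_3(\G_0,\partial\G_0;\mathbb Z_2)$. This group vanishes if the connected manifold $\G_0$ is noncompact. Otherwise it is generated by the fundamental class. So $\G_0$ is compact and $\partial\G_0=S$.

The maps $\G_0\to M_1$ and $\G_0\to M_2$ are therefore coverings. Each point of $\partial M$ has exactly one preimage, so both are diffeomorphisms. The induced map $M_1\to M_2$ is an isometry that fixes $\partial M$. \qed

\begin{thebibliography}{99}\small
\bibitem{ADFL} A. Alarc\'on, B. Drinovec Drnov\v sek, F. Forstneri\v c and F. J. L\'opez, Minimal surfaces in minimally convex domains, Trans. Amer. Math. Soc. 371 (2019).
\bibitem{AF} A. Alarc\'on and F. Forstneri\v c, The Calabi--Yau problem, null curves, and Bryant surfaces, Math. Ann. 363 (2015).
\bibitem{ABN} S. Alexakis, T. Balehowsky and A. Nachman, Determining a Riemannian metric from minimal areas, Adv. Math. 366 (2020), 107025.
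\bibitem{ALLS} S. Alvarez, T. Lefeuvre, B. Lowe and G. A. Smith, Foliated Plateau problems, surface Radon transforms, and boundary area rigidity in dimension three, arXiv:2609.29470.
\bibitem{BCFK} N. Bao, C. Cao, S. Fischetti and C. Keeler, Towards bulk metric reconstruction from extremal area variations, Class. Quantum Grav. 36 (2019).
\bibitem{BGG} R. Bryant, P. Griffiths and D. Grossman, Exterior Differential Systems and Euler--Lagrange Partial Differential Equations, University of Chicago Press, 2003.
\bibitem{BLST} L. Busch, T. Liimatainen, M. Salo and L. Tzou, Generalized boundary rigidity and minimal surface transform, arXiv:2510.23366.
\bibitem{CLLT} C. I. C\^arstea, M. Lassas, T. Liimatainen and L. Tzou, Recovering a Riemannian manifold from minimal surface areas, arXiv:2610.13405.
\bibitem{CLT} C. I. C\^arstea, T. Liimatainen and L. Tzou, The Calder\'on problem on Riemannian surfaces and of minimal surfaces, arXiv:2406.16944.
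\bibitem{Ch} C.-K. K. Chien, On evolution of mean curvature and minimal areas in general codimension for inverse problems, arXiv:2611.11837.
\bibitem{DLZ} M.-H. Ding, H. Liu and G.-H. Zheng, Determining a stationary mean field game system from full/partial boundary measurement, arXiv preprint, August 2023.
\bibitem{DF} B. Drinovec Drnov\v sek and F. Forstneri\v c, Holomorphic curves in complex spaces, Duke Math. J. 139 (2007).
\bibitem{FO} A. Feizmohammadi and L. Oksanen, An inverse problem for a semi-linear elliptic equation in Riemannian geometries, J. Differential Equations 269 (2020).
\bibitem{GSUZ} H. Grebnev, P. Stefanov, G. Uhlmann and H. Zhou, The linearized minimal surfaces problem, arXiv:2606.24682.
\bibitem{HL} F. R. Harvey and H. B. Lawson, Geometric plurisubharmonicity and convexity: an introduction, Adv. Math. 230 (2012).
\bibitem{HeW} O. Hershkovits and B. White, Avoidance for set-theoretic solutions of mean-curvature-type flows, Comm. Anal. Geom. 31 (2023).
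\bibitem{HoW} D. Hoffman and B. White, On the number of minimal surfaces with a given boundary, Ast\'erisque 322 (2008); arXiv:0807.0933.
\bibitem{Ho} L. H\"ormander, $L^2$ estimates and existence theorems for the $\bar\partial$ operator, Acta Math. 113 (1965).
\bibitem{IUY} O. Imanuvilov, G. Uhlmann and M. Yamamoto, Partial Cauchy data for general second order elliptic operators in two dimensions, Publ. Res. Inst. Math. Sci. 48 (2012).
\bibitem{KLU} Y. Kurylev, M. Lassas and G. Uhlmann, Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations, Invent. Math. 212 (2018).
\bibitem{LLLS} M. Lassas, T. Liimatainen, Y.-H. Lin and M. Salo, Inverse problems for elliptic equations with power type nonlinearities, J. Math. Pures Appl. 145 (2021).
\bibitem{LU} M. Lassas and G. Uhlmann, On determining a Riemannian manifold from the Dirichlet-to-Neumann map, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).
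\bibitem{MY} W. H. Meeks III and S.-T. Yau, The existence of embedded minimal surfaces and the problem of uniqueness, Math. Z. 179 (1982).
\bibitem{RT} S. Ryu and T. Takayanagi, Holographic derivation of entanglement entropy from AdS/CFT, Phys. Rev. Lett. 96 (2006), 181602.
\bibitem{SUV} P. Stefanov, G. Uhlmann and A. Vasy, Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge, Ann. of Math. 194 (2021).
\bibitem{TT} F. Tomi and A. J. Tromba, Extreme curves bound embedded minimal surfaces of the type of the disc, Math. Z. 158 (1978).
\bibitem{W87} B. White, Curvature estimates and compactness theorems in 3-manifolds for surfaces that are stationary for parametric elliptic functionals, Invent. Math. 88 (1987).
\bibitem{W89} B. White, New applications of mapping degrees to minimal surface theory, J. Differential Geom. 29 (1989).
\bibitem{W00} B. White, The size of the singular set in mean curvature flow of mean-convex sets, J. Amer. Math. Soc. 13 (2000).
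\bibitem{W09} B. White, Which ambient spaces admit isoperimetric inequalities for submanifolds?, J. Differential Geom. 83 (2009).
\end{thebibliography}

\end{document}
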